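\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\fe}{\mathfrak e}
\newcommand{\Rs}{R^\sharp}
\newcommand{\av}[1]{\langle #1\rangle_y}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Err}{Err}

\begin{document}
\title[The critical length for Poiseuille flow]{The critical length for stability of Poiseuille flow with viscous inflow boundary condition}
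\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider plane Poiseuille flow in a channel $(0,L)\times(0,1)$, with small viscosity $\e$ and the viscous inflow boundary condition of Guo and Yang. The walls are no-slip, except on arbitrarily short fixed segments next to the inlet and the outlet. We show that $\e^{-1/7}$ is the critical length, up to a logarithm, for stability with bounds algebraic in $\e$. If $L\le c\e^{-1/7}$, the flow is linearly and nonlinearly asymptotically stable, with an algebraic threshold and decay rate $c\e^{1/3}L^{-2/3}$. No symmetry is imposed on the perturbation. If $L\ge C\e^{-1/7}|\log\e|$, the linearized flow amplifies some perturbations by a factor at least $\exp(c\e^{1/7}L)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{The problem setup}

Let $\Omega=(0,L)\times(0,1)$ with $L\ge1$. The Poiseuille flow $(U,0)$, $U(y)=y(1-y)$, is an exact steady solution of the unforced Navier--Stokes equations with viscosity $\e$. Write the perturbed velocity as $(U+\phi_y,-\phi_x)$ and set $\omega=\Delta\phi$. Then
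\begin{equation}\label{NS}
\omega_t+U\omega_x+2\phi_x-\e\Delta\omega=-\phi_y\omega_x+\phi_x\omega_y ,
\end{equation}
and the linearized equation is
\begin{equation}\label{LNS}
\omega_t+U\omega_x+2\phi_x-\e\Delta\omega=0 .
\end{equation}
At the two ends we impose the viscous inflow boundary condition of \cite{GY}:
\begin{equation}\label{ends}
\phi=\phi_{xx}=0\ \text{ on }x=0,\qquad \phi_x=\phi_{xxx}=0\ \text{ on }x=L .
\end{equation}

To describe the walls, fix $d\in(0,\frac14]$ and a nonnegative $m_0\in C_c^\infty((0,2d))$ with $m_0(d)>0$. For $m_*\in[0,1]$, put
$$
m(x)=m_*+m_0(x)+m_0(L-x),\qquad \Gamma=(d,L-d).
$$
With $\partial_n$ the inward normal derivative, we require on $y=0$ and $y=1$ that
\begin{equation}\label{walls}
\phi=0,\qquad \partial_n\phi=m^2\omega\ \text{ for }x\in\Gamma,\qquad \omega=0\ \text{ for }x\notin\overline\Gamma .
\end{equation}
The main case is $m_*=0$, in which \eqref{walls} is the \emph{no-slip condition} on the whole of $2d\le x\le L-2d$. We call the remaining end segments the collars.

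These conditions are understood variationally. Let
\begin{gather*}
H=\{\phi\in H^1(\Omega):\phi=0\text{ on }y=0,\ y=1,\ x=0\},\qquad \|\phi\|_H=\|\nabla\phi\|_{L^2},\\
\cW=\{\phi\in H\cap H^2(\Omega):\phi_x=0\text{ on }x=L\}.
\end{gather*}
Let $V$ consist of the $\phi\in\cW$ for which $\partial_n\phi=mj_\phi$ on $\Gamma\times\{0,1\}$ with $j_\phi\in L^2$, normalized by $j_\phi=0$ where $m=0$. Set $\|\phi\|_V^2=\|\Delta\phi\|_{L^2}^2+\|j_\phi\|_{L^2}^2$. The Stokes operator $\cA$ is the positive self-adjoint operator on $H$ defined by this form. It has compact resolvent. Equation \eqref{LNS} with \eqref{ends}--\eqref{walls} reads $\phi_t+\cL\phi=0$, where
$$
\cL=\e\cA+B,\qquad (B\phi,\zeta)_H=(U\omega+2\phi,\zeta_x)_{L^2(\Omega)}-(U\omega+2\phi,\zeta)_{L^2(x=L)} .
$$
We will see in Section \ref{sec:prelim} that $-\cL$ generates an analytic semigroup on $H$.

\subsection{Main results}

All constants may depend on $d$ and $m_0$. They do not depend on $\e$, $L$ or $m_*$.

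\subsubsection{Main results below the critical length}

\begin{theorem}[Linear stability]\label{thm:lin}
There are $\kappa_0,c_1>0$ such that the following holds if
\begin{equation}\label{length}
\e L^7\le\kappa_0 .
\end{equation}
Set $\gamma=c_1\e^{1/3}L^{-2/3}$. For $\Re\lambda\ge-\gamma$ the operator $\lambda+\cL$ is invertible, and
\begin{equation}\label{res}
(1+|\lambda|)\|\phi\|_H+\e\|\cA\phi\|_H\lesssim\e^{-1}\|(\lambda+\cL)\phi\|_H .
\end{equation}
Every solution of \eqref{LNS}--\eqref{walls} with data $\phi_0\in H$ satisfies
\begin{equation}\label{decay}
\|\nabla\phi(t)\|_{L^2}\lesssim\e^{-1}|\log\e|\,e^{-\gamma t}\|\nabla\phi_0\|_{L^2},\qquad t\ge0 .
\end{equation}
\end{theorem}

\begin{theorem}[Nonlinear stability]\label{thm:nonlin}
Assume \eqref{length}. There is $c_0>0$ such that, if $\|\phi_0\|_V\le c_0\e^{11/2}$, then \eqref{NS}, \eqref{ends}, \eqref{walls} has a unique global solution in $L^\infty_tD(\cA^{3/8})\cap L^2_tD(\cA^{7/8})$ with data $\phi_0$. It satisfies
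$$
\|\nabla\phi(t)\|_{L^2}\lesssim\e^{-5/2}e^{-\gamma t}\|\phi_0\|_V,\qquad t\ge0 .
$$
\end{theorem}

\subsubsection{Main result above the critical length}

\begin{theorem}[Exponential amplification]\label{thm:amp}
Let $m_*=0$. There are $c_2,C_2>0$ such that, for all small $\e$ and all $L\ge C_2\e^{-1/7}|\log\e|$,
$$
\sup_{0\le t\le\e^{-2/7}L}\|e^{-t\cL}\|_{H\to H}\ge\exp\big(c_2\e^{1/7}L\big).
$$
\end{theorem}

Some comments on these statements are in order.
\begin{itemize}
\item The exponent $\frac17$ is sharp. Take $m_*=0$ and $L=\e^{-\alpha}$. The largest amplification of the kinetic energy is bounded by a fixed power of $\e^{-1}$ if $0\le\alpha<\frac17$. It is at least $\exp(c\e^{1/7-\alpha})$ if $\alpha>\frac17$.

\item The long-channel theorems of Guo and Yang \cite{GY} require a slip length $A\e^{1/3}$ with $A^3\gg L$, and a stream function that is odd about the centerline. The first condition makes the slip length larger than the wall layer. The second excludes the parity class of the Tollmien--Schlichting waves. Theorems \ref{thm:lin} and \ref{thm:nonlin} need neither: away from the collars the slip length is an arbitrary number $m_*^2\in[0,1]$. For fixed $L$ the decay rate $\e^{1/3}$ of \cite{GY} is retained.

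\item The collars are needed in the proof. Where a no-slip wall meets the inlet or the outlet, rescaling by $\sqrt\e$ produces a problem in a quadrant with no small parameter, which we have not solved. The case $d=0$ remains open.

\item The powers of $\e$ in front of the norms have not been optimized. In particular, $\frac{11}2$ is much larger than the thresholds $\frac23$ and $\frac56+$ obtained in \cite{GY} for slipping walls. We treat only the Poiseuille profile, and Theorem \ref{thm:amp} does not assert the existence of an unstable eigenvalue.
\end{itemize}

\subsection{Background and motivations}

In an infinite channel with no-slip walls, Poiseuille flow is linearly unstable at high Reynolds number. This was predicted by Heisenberg and Lin (see \cite{Lin}) and proved by Grenier, Guo and Nguyen \cite{GGN}. The unstable Tollmien--Schlichting waves have wavenumbers between the orders $\e^{1/7}$ and $\e^{1/11}$. Almog and Helffer \cite{AH} proved stability of even modes outside this band, and Li, Wang and Zhang \cite{LWZ} constructed the two neutral branches. For a fixed period, Chen, Li, Shen and Zhang \cite{CLSZ} proved nonlinear stability with no-slip walls. All these works treat one streamwise Fourier mode at a time.

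A laboratory channel is finite, and the fluid enters at one end and leaves at the other. Stability then does not follow from the behavior of Fourier modes, because the ends couple all wavenumbers and the pressure carries information upstream. Such feedback can sustain oscillations in an open flow \cite{BH}. For Poiseuille flow, Deissler \cite{De} found numerically that the instability is convective, and Xu and Rusak \cite{XR} computed spectra in finite channels. The length $\e^{-1/7}$ appears in Smith's formal theory of upstream influence \cite{Sm}.

The rigorous high Reynolds number theory in this setting was started by Guo and Yang \cite{GY}; see \cite{GW} for the Euler equations. They combine a weight that decreases downstream with a multiplier built from the Rayleigh vorticity. The resulting identity contains the wall vorticity with the wrong sign, and they control this term through the slip. With no-slip walls the term is the source of the Tollmien--Schlichting instability, so it cannot be absorbed for all lengths. The purpose of this paper is to find the lengths for which it can.

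\subsection{Notations}

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2$ norm and inner product, the latter linear in its first argument. A subscript $L$ indicates restriction to $x=L$. We put $\av f=\int_0^1f\,dy$, $\jb k=(1+|k|^2)^{1/2}$ and $D=-i\partial_x$. The norm of the antidual $H^*$ is $\|\cdot\|_*$, and $\Delta^{-1}$ is the inverse of $\Delta:\cW\to L^2$. Reflection in $x$ shows that $\|\nabla^2\phi\|=\|\Delta\phi\|$ on $\cW$. In Sections \ref{sec:stab} and \ref{sec:layer},
$$
\kappa=\e L^7,\qquad \delta=(\e L)^{1/3},\qquad\text{so that}\quad \delta\le\delta L^2=\kappa^{1/3}.
$$

\subsection{Overview of the proof}

The exponent can be read off from long waves $\phi\approx A(x)U(y)$. The Rayleigh vorticity $R=U\omega+2\phi$ controls $A''$, so $A$ may be as large as $L^2R$. The slip of such a wave is removed by a wall layer of thickness $\delta$, which displaces the outer flow by $\delta A$. The gain of this loop is $\delta L^2=\kappa^{1/3}$.

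To make this rigorous, we split the vorticity into a part that vanishes on the walls and an Airy layer, as Chen, Li, Wei and Zhang \cite{CLWZ} did for periodic Couette flow. For the first part we use the multiplier of \cite{GY}, which is a weighted form of Arnold's energy--Casimir functional. It leaves a residual term $(\phi_t,\phi_x)$. Without the parity assumption, the factor $\phi_x$ is of size $LR$. Proposition \ref{prop:flux} gives a one-sided bound for this term that is uniform in $L$.

The layer cannot be inverted mode by mode, since the wall vorticity is supported in $\overline\Gamma$. We factor the symbol that maps wall vorticity to slip velocity into two factors with positive real part. Testing with one of them gives a coercive estimate that survives the restriction to $\Gamma$.

Section \ref{sec:stab} proves Theorems \ref{thm:lin} and \ref{thm:nonlin}, assuming the properties of the layer. Section \ref{sec:amp} proves Theorem \ref{thm:amp} by building wave packets from Tollmien--Schlichting waves with complex wavenumber. The layer is constructed in Section \ref{sec:layer}, and the facts on the Airy function are in Appendix \ref{sec:airy}.

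\section{Stability below the critical length}\label{sec:stab}

\subsection{Preliminary estimates}\label{sec:prelim}

\begin{lemma}\label{lem:g}
Let $\phi\in D(\cA)$. There are $g_0,g_1\in H^{-1/2}(\R)$, supported in $\overline\Gamma$, such that $mg_i=j_\phi(\cdot,i)1_\Gamma$ and
\begin{equation}\label{wallvort}
(\omega,\Delta\zeta)+\sum_{i=0,1}\langle g_i,\partial_n\zeta(\cdot,i)\rangle=(\cA\phi,\zeta)_H,\qquad\zeta\in\cW .
\end{equation}
Moreover,
\begin{equation}\label{Bbound}
\|B\phi\|_H\lesssim\|\omega\|+\|\omega\|_L\lesssim\|\phi\|_V^{1/2}\|\cA\phi\|_H^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The functional $\zeta\mapsto(\cA\phi,\zeta)_H-(\omega,\Delta\zeta)=-(\omega+\cA\phi,\Delta\zeta)$ is bounded on $\cW$ and equals $(j_\phi,j_\zeta)$ on $V$. Hence it depends only on $\partial_n\zeta|_{\Gamma\times\{0,1\}}$, which defines $g_i$. Taking $\partial_n\zeta=m\eta$ with $\eta$ smooth identifies $mg_i$.

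By \eqref{wallvort}, $\omega+\cA\phi$ is harmonic. For $x>L-d$ it satisfies homogeneous Dirichlet conditions on the walls and a homogeneous Neumann condition on $x=L$. Reflection and interior estimates give $\|\omega\|_{H^1(x>L-d/2)}\lesssim\|\omega\|+\|\cA\phi\|_H\lesssim\|\cA\phi\|_H$. The trace inequality yields \eqref{Bbound}.
\end{proof}

By \eqref{Bbound}, $\|B(\lambda+\e\cA)^{-1}\|\lesssim\e^{-3/4}|\lambda|^{-1/4}$ when $|\arg\lambda|\le\frac{3\pi}4$. Thus, for small $\e$ and every $L$,
\begin{equation}\label{large}
|\lambda|\|\phi\|_H+\e\|\cA\phi\|_H\lesssim\|(\lambda+\cL)\phi\|_H\qquad\text{if }|\lambda|\ge\e^{-4},\ |\arg\lambda|\le\tfrac{3\pi}4 .
\end{equation}
It follows that $\cL$ has compact resolvent and that $e^{-t\cL}$ is an analytic semigroup, uniformly bounded for $t\le\e^4$.

We use two Hardy inequalities from \cite[Lemma 2.1 and Appendix A]{GY}. For $v\in H^1(0,1)$,
\begin{equation}\label{hardy}
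\|v\|^2\lesssim\delta^{-2}\|Uv\|^2+\delta\|\sqrt Uv'\|^2,\qquad \|v-v(\tfrac12)\|\le2\|Uv'\| .
\end{equation}

The next lemma separates the long waves. For $\psi\in\cW$, set
$$
R=U\Delta\psi+2\psi,\qquad q=\psi/U,\qquad A=30\av{U\psi},\qquad \tilde q=q-A,\qquad\tilde\psi=U\tilde q .
$$
Since $\av{U^2}=\frac1{30}$, we have $\av{U\tilde\psi}=0$.

\begin{lemma}\label{lem:kin}
We have $A''=30\av R$ and $A(0)=A'(L)=0$. Furthermore,
\begin{gather}
\|\tilde\psi_x\|\le1.2\|R\|,\qquad\|\av{\tilde\psi}\|\le\frac{2.4}{\sqrt{840}}\|R\|,\qquad\|\tilde q\|+\|\nabla\tilde\psi\|\lesssim\|R\|,\label{kin1}\\
\|A\|+\|\nabla\psi\|\lesssim L^2\|R\|,\qquad\|A'\|+\|\psi_x\|\lesssim L\|R\| .\label{kin2}
\end{gather}
\end{lemma}

\begin{proof}
Note that $R=\operatorname{div}(U^2\nabla q)$. Integration in $y$ gives the equation for $A$. Next let $q^\circ=q-\av q$. Then $\tilde q=q^\circ+\av{(1-30U^2)q^\circ}$ is an orthogonal sum, and $\av{(1-30U^2)^2}=\frac37$. Hence \eqref{hardy} gives $\|\tilde q\|^2\le\frac{40}7\|U\tilde q_y\|^2$. Since $\av{U^2\tilde q}=0$,
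$$
\|U\tilde q_x\|^2+\|U\tilde q_y\|^2=-(R,\tilde q)\le2.4\|R\|\|U\tilde q_y\| .
$$
Therefore $\|U\tilde q_y\|\le2.4\|R\|$ and $\|U\tilde q_x\|\le1.2\|R\|$. Finally $U-5U^2=\frac12(U^2U')'$, so $\av{\tilde\psi}=-\frac12\av{U^2U'\tilde q_y}$, and $\av{(UU'/2)^2}=\frac1{840}$. This proves \eqref{kin1}. The Poincar\'e inequality in $x$ gives \eqref{kin2}.
\end{proof}

From now on $\kappa$ and $c_1$ are small, and
\begin{equation}\label{setting}
\phi\in D(\cA),\qquad(\lambda+\cL)\phi=F\in H,\qquad\Re\lambda\ge-\gamma,\qquad|\lambda|\le\e^{-4}.
\end{equation}
At wavenumber $k$, the wall layer has thickness
$$
h(k)=\Big(\e^{-1/3}|L^{-1}+ik|^{1/3}+(|\lambda|/\e)^{1/2}+|k|\Big)^{-1}\le h_*:=\min\{\delta,(\e/|\lambda|)^{1/2}\}.
$$
The following decomposition is proved in Section \ref{sec:layer}.

\begin{proposition}\label{prop:layer}
Assume \eqref{setting}. There are $w\in H$, $\omega^b\in L^2$ and a finite $\cG\ge0$ with $\omega=w+\omega^b$ and the following properties. Put
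$$
\psi=\Delta^{-1}w,\qquad\phi^b=\Delta^{-1}\omega^b,\qquad R=Uw+2\psi,\qquad\Rs=R+2\phi^b .
$$
\begin{enumerate}
\item[(i)] $\|U^j\omega^b\|\lesssim h_*^j\cG$ for $j=0,1,2$, and $\|\omega^b\|_L\lesssim\cG$.
\item[(ii)] For some $f$ with $\|f\|_*\lesssim\|F\|_H+\e\cG$,
\begin{equation}\label{outer}
\lambda(w,\zeta)+(\Rs_x,\zeta)+\e(\nabla w,\nabla\zeta)=\langle f,\zeta\rangle,\qquad\zeta\in H .
\end{equation}
\item[(iii)] If $s_i\in H^{1/2}(\R)$ equals $e^{-x/L}\partial_n\psi(\cdot,i)$ on $(0,L)$, then $\cG\lesssim\sum_{i=0,1}\|h(D)^{-1/2}s_i\|$.
\end{enumerate}
\end{proposition}

By (i) and the Cauchy--Schwarz inequality, $\|U\omega^b\|_{L^2_xL^1_y}\lesssim h_*^{3/2}\cG$. Also $|\Delta^{-1}v|\lesssim U\sup_y|\partial_y\Delta^{-1}v|$. The Sobolev inequality in $y$ then gives
\begin{equation}\label{phib}
|(v,\phi^b)|=|(\Delta^{-1}v,\omega^b)|\lesssim h_*^{3/2}\cG\|v\|_*^{1/2}\|v\|^{1/2},\qquad\text{and so}\quad\|\phi^b\|\lesssim\delta^{3/2}\cG .
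\end{equation}

We apply Lemma \ref{lem:kin} to this $\psi$, and define
\begin{gather*}
\cD=\|R\|^2+L\|\Rs\|_L^2+\delta^3\|\sqrt U\nabla w\|^2,\qquad\cD_+=\cD+\delta^3\cG^2+\frac L\e\|F\|_H^2,\\
\cE=\|R/\sqrt{2U}\|^2+\|U\nabla q\|^2 .
\end{gather*}
Since $U(w+2A)=R-2\tilde\psi$, the first inequality in \eqref{hardy} gives $\|w+2A\|\lesssim\delta^{-1}\cD^{1/2}$. Recall that $L^2\le\delta^{-1}$, and note that $R/U=w+2A+2\tilde q$. We obtain
\begin{equation}\label{wbound}
\|w\|+\|\tilde\psi\|_{H^2}\lesssim\delta^{-1}\cD^{1/2},\qquad\cE\lesssim\delta^{-1}\cD .
\end{equation}
Taking $\zeta=\psi$ in \eqref{outer} gives
\begin{equation}\label{testpsi}
|\lambda|\|\nabla\psi\|^2\le\|\Rs\|\|\psi_x\|+\|\Rs\|_L\|\psi\|_L+\e\|w\|^2+\|f\|_*\|\nabla\psi\| .
\end{equation}

\subsection{Linear stability estimates}

Let $W=NL-x$, with a large constant $N$ to be chosen. We take the real part of \eqref{outer} with
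$$
\zeta=\tfrac12W\Rs=W(\tfrac12Uw+\phi).
$$
Recall that $\delta^3=\e L$.

\subsubsection{Rayleigh term}
Since $\Rs=0$ on $x=0$,
\begin{equation}\label{ray}
\Re(\Rs_x,\zeta)=\frac14\|\Rs\|^2+\frac{(N-1)L}4\|\Rs\|_L^2 .
\end{equation}

\subsubsection{Dissipation term}
Because $w$ vanishes on the walls, integration by parts produces no boundary term:
$$
\Re(\nabla w,\nabla\zeta)=\tfrac12\|\sqrt{WU}\nabla w\|^2+\tfrac12\|\sqrt Ww\|^2+\Re\big[-\tfrac12(w_x,Uw)-(Ww,\omega)+(w,\phi_x)-(w_x,\phi)\big].
$$
Here $|(w_x,\phi)|\lesssim\|Uw_x\|\|\phi_y\|$ by Hardy's inequality, and $\|\nabla\phi\|\lesssim\|\omega\|\lesssim\|w\|+\cG$. For the force we use $\|\nabla\zeta\|\lesssim NL(\|U\nabla w\|+\|w\|+\cG)$. Hence
\begin{equation}\label{dis}
\Re\big[\e(\nabla w,\nabla\zeta)-\langle f,\zeta\rangle\big]\ge\frac{N-2}2\delta^3\|\sqrt U\nabla w\|^2-C_N\Big(\delta^3\|w\|^2+\delta^3\cG^2+\frac L\e\|F\|_H^2\Big).
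\end{equation}

\subsubsection{Temporal term}
Using $w=R/U-2q$ and $R=\operatorname{div}(U^2\nabla q)$, we find
\begin{equation}\label{tem}
\Re\lambda(w,\zeta)=(\Re\lambda)\,\cE_W-X+\Re\big[\lambda(Ww,\phi^b)\big],\qquad X:=\Re(\lambda\psi,\psi_x).
\end{equation}
Here $\cE_W$ is $\cE$ with the weight $W$ inserted in both integrals, so $(N-1)L\cE\le\cE_W\le NL\cE$. We have $\|Ww\|_*\lesssim NL\|\nabla\psi\|$ and $|\lambda|h_*^2\le\e$. Thus \eqref{phib} gives
\begin{equation}\label{tem2}
|\lambda(Ww,\phi^b)|\lesssim N\delta^3\cG\big(h_*^{-1}\|\nabla\psi\|\|w\|\big)^{1/2}.
\end{equation}

\subsubsection{Estimate of the residual term}
The term $X$ has to be compared with $\frac14\|R\|^2$ in \eqref{ray}, so the size of the constant matters. Set
$$
\fe^2=L\|\Rs\|_L^2+\delta^3\big(\|\sqrt U\nabla w\|^2+\|w\|^2+\cG^2\big)+\frac L\e\|F\|_H^2 .
$$
Then $\|\Rs-R\|\lesssim\fe$ and $\e\|w\|+\|f\|_*\lesssim(\e/L)^{1/2}\fe$.

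\begin{proposition}\label{prop:flux}
If $\kappa$ is small, then $X\le0.23\|R\|^2+C\fe^2+C|\Re\lambda|\cE$, where $C$ does not depend on $N$.
\end{proposition}

\begin{proof}
Suppose first that $|\lambda|\ge1$. By \eqref{testpsi}, $|\lambda|\|\nabla\psi\|^2\le(\|R\|+C\fe)^2+2\fe^2$. Since $\|\psi\|\le\|\psi_y\|/\pi$, we have $X\le\frac1{2\pi}|\lambda|\|\nabla\psi\|^2$, and the claim follows.

Now let $|\lambda|\le1$. We write $\Err$ for any quantity bounded by
$$
C\big(\fe\|R\|+\fe^2+\delta^{3/2}\|R\|^2+|\Re\lambda|\cE\big).
$$
It suffices to prove $X\le0.22\|R\|^2+\Err$. Put $a=\lambda A$ and $b=\lambda\av{\tilde\psi}$. By orthogonality,
\begin{equation}\label{Xsplit}
X=\Re(\lambda\tilde\psi,\tilde\psi_x)+\tfrac1{30}\Re(a,A').
\end{equation}

\emph{Step 1: bounds for $\lambda\psi$.} By \eqref{outer}, the function $Y=\lambda\psi-\e w\in H$ satisfies
\begin{equation}\label{Yeq}
(\nabla Y,\nabla\zeta)=-(\Rs,\zeta_x)+(\Rs,\zeta)_L-\langle f,\zeta\rangle,\qquad\zeta\in H .
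\end{equation}
Hence $\|Y-Y^0\|_H\lesssim\fe$, where $Y^0\in H$ solves $(\nabla Y^0,\nabla\zeta)=-(R,\zeta_x)$. Taking $\zeta=Y^0$ gives $\|Y^0_x\|\le\|R\|$ and $\|Y^0_y\|\le\frac12\|R\|$.

The squared $L^2$ distance from $\sqrt2\sin\pi y$ to the span of $U$ is $1-960/\pi^6<0.0015$. Expanding in sines, any $v\in H^1_0(0,1)$ is therefore within distance $(\frac1{4\pi^2}+\frac{0.0015}{\pi^2})^{1/2}\|v'\|\le\frac16\|v'\|$ of that span. We also have $b=\av{(1-5U)\lambda\tilde\psi}$ and $\av{(1-5U)^2}=\frac16$. Consequently
\begin{equation}\label{Ybounds}
\|\lambda\tilde\psi\|\le\frac{\|R\|}{12}+C\fe,\qquad\|b\|\le\frac{\|R\|}{12\sqrt6}+C\fe,\qquad\|a'\|\le\sqrt{30}\|R\|+C\fe,
\end{equation}
and $\|a\|\lesssim\|R\|+\fe$.

\emph{Step 2: an equation for the long waves.} Let
$$
Z=\av{U(Y_x+\Rs)}=\tfrac1{30}a'+\av{U\Rs}-\e\av{Uw_x}.
$$
Take $\zeta=U(y)\eta(x)$ in \eqref{Yeq}, with $\eta\in H^1(0,L)$ and $\eta(0)=0$. Since $-U''=2$ and $\av U=\frac16$, we get
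\begin{equation}\label{ode}
\big|(Z,\eta')+(\tfrac13a+2b,\eta)\big|\lesssim\fe\big(|\eta(L)|+(\e/L)^{1/2}\|\eta\|_{H^1}\big).
\end{equation}
The choice $\eta=a$ yields
\begin{equation}\label{Za}
\Re(Z,a')\le3\|b\|^2+\Err\le\tfrac1{288}\|R\|^2+\Err .
\end{equation}

Next choose $\eta=A'-A'(0)\beta$, where $\beta=(1-x/\e)_+$. Since $|A'(0)|\lesssim L^{1/2}\|R\|$, we have $\|\eta\|_{H^1}\lesssim(L/\e)^{1/2}\|R\|$. Also $\eta(L)=0$, so the right side of \eqref{ode} is $\Err$. To evaluate the terms containing $\beta$, use $A(0)=0$ and $\Rs|_{x=0}=0$:
$$
(Z,\beta')=-\frac1\e\int_0^\e Z\,dx=-\frac\lambda{30}A'(0)+O\big(\sqrt\e(\|A''\|+\|Uw_x\|+\|\phi_x\|)\big).
$$
The last error is $O(\sqrt\e\|R\|+L^{-1/2}\fe)$, and the same bound holds for $(\frac13a+2b,\beta)$. After multiplication by $\overline{A'(0)}$ both errors are $\Err$. Finally $|A'(0)|^2\le2\|A'\|\|A''\|\lesssim\cE$, so $(\Re\lambda)|A'(0)|^2=\Err$. We conclude that
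$$
\Re(Z,A'')+\Re(\tfrac13a+2b,A')=\Err .
$$
Moreover, $\Re(b,A')=-\Re(\av{\tilde\psi},a')+\Err$, because $\lambda+\bar\lambda=2\Re\lambda$. Therefore
\begin{equation}\label{aA}
\tfrac1{30}\Re(a,A')=-3\Re(Z,\av R)+\tfrac15\Re(\av{\tilde\psi},a')+\Err .
\end{equation}

\emph{Step 3: conclusion.} Up to an error $O(\fe)$ in $L^2$, we have $\av R=5Z-\frac16a'+\av{(1-5U)R}$. By \eqref{Za},
$$
-3\Re(Z,\av R)\le-15\|Z\|^2+\frac3{\sqrt6}\|Z\|\|R\|+\frac12\Re(Z,a')+\Err\le\Big(\frac1{40}+\frac1{576}\Big)\|R\|^2+\Err .
$$
We insert this in \eqref{aA} and \eqref{Xsplit}, and bound the other two terms by \eqref{kin1} and \eqref{Ybounds}. The result is
$$
X\le\Big(\frac{1.2}{12}+\frac{2.4}{5\sqrt{28}}+\frac1{40}+\frac1{576}\Big)\|R\|^2+\Err .
$$
The constant is less than $0.22$.
\end{proof}

\subsubsection{Estimate of the slip velocity}
Extend $\psi$ to $\R\times(0,1)$ by odd reflection across $x=0$ and even reflection across $x=L$. Fix $\vartheta\in C_c^\infty(\R)$ equal to $e^{-x}$ on $[0,1]$, and set
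$$
\Psi=\vartheta(x/L)\psi,\qquad\cT^2=\Big(h_*^{-1}\|\nabla\psi\|+\e^{-1/3}\||D|^{1/3}\Psi_y\|+\|w\|\Big)\|w\| .
$$

\begin{lemma}\label{lem:slip}
We have $\cG\lesssim\cT$ and $\delta^3\cT^2\lesssim\kappa^{1/6}\cD_+$.
\end{lemma}

\begin{proof}
Let $s_i=\partial_n\Psi(\cdot,i)$. Then $|\hat s_i(k)|^2\lesssim\|\hat\Psi_y(k,\cdot)\|\|\hat\Psi_{yy}(k,\cdot)\|$. We also have $\|\Psi\|_{H^2}\lesssim\|w\|$ and $h^{-1}\lesssim h_*^{-1}+\e^{-1/3}|k|^{1/3}+|k|$. So the first claim follows from Proposition \ref{prop:layer}(iii).

In \eqref{testpsi} we use \eqref{kin2}, \eqref{wbound} and $\|\psi\|_L\le L^{1/2}\|\psi_x\|$. This gives $|\lambda|\|\nabla\psi\|^2\lesssim L\cD_+$, and hence
$$
h_*^{-1}\|\nabla\psi\|\lesssim\big(\delta^{-1}L^2+(L/\e)^{1/2}\big)\cD_+^{1/2}.
$$
Next split $\psi=AU+\tilde\psi$, and interpolate each part between $L^2$ and $H^1$ in $x$. By \eqref{kin1}, \eqref{kin2} and \eqref{wbound},
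$$
\||D|^{1/3}\Psi_y\|\lesssim(L^{5/3}+\delta^{-1/3})\cD^{1/2}.
$$
Since $\delta^3\|w\|\lesssim\delta^2\cD^{1/2}$, we obtain
$$
\delta^3\cT^2\lesssim\Big(\delta L^2+\delta^2(L/\e)^{1/2}+\delta^2\e^{-1/3}L^{5/3}+\delta^{5/3}\e^{-1/3}+\delta\Big)\cD_+ .
$$
The five coefficients are at most $\kappa^{1/3}$, $\kappa^{1/6}$, $\kappa^{1/3}$, $\kappa^{2/9}$ and $\kappa^{1/3}$, respectively.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:lin}}
Assume \eqref{setting}. Add \eqref{ray}--\eqref{tem}, and apply \eqref{tem2} and Proposition \ref{prop:flux}. Note that $\frac14\|\Rs\|^2\ge0.24\|R\|^2-C\delta^3\cG^2$.

We first fix $N$ so large that the positive terms proportional to $N$ absorb
$$
C\big(L\|\Rs\|_L^2+\delta^3\|\sqrt U\nabla w\|^2+(\Re\lambda)_+\cE\big).
$$
If $\Re\lambda<0$, the terms containing $\cE$ are bounded by $CNL\gamma\cE\lesssim Nc_1\cD$, by \eqref{wbound}. We fix $c_1$ so small that they are absorbed too. Using Lemma \ref{lem:slip}, we are left with
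$$
\cD_+\lesssim\delta^3\cT^2+\frac L\e\|F\|_H^2\lesssim\kappa^{1/6}\cD_++\frac L\e\|F\|_H^2 .
$$
For $\kappa_0$ small this gives $\cD_+\lesssim(L/\e)\|F\|_H^2$, and then $\|w\|+\cG\lesssim\e^{-1}\|F\|_H$.

On $x=L$ we have $U\omega+2\phi=\Rs+U\omega^b$. Hence $\|\phi\|_H+\|B\phi\|_H\lesssim\e^{-1}\|F\|_H$. The identity $(\lambda+1+\e\cA)\phi=F+\phi-B\phi$ and the spectral theorem now yield \eqref{res} for $|\lambda|\le\e^{-4}$. Larger $\lambda$ are covered by \eqref{large}. Since $\cL$ has compact resolvent, $\lambda+\cL$ is invertible.

By a Neumann series, the bound $\|(\lambda+\cL)^{-1}\|\lesssim\e^{-1}(1+|\lambda|)^{-1}$ extends to $\Re\lambda\ge-\gamma-c\e|\Im\lambda|$. Integration along the boundary of this sector gives
$$
\|e^{-t\cL}\|\lesssim\e^{-1}e^{-\gamma t}\int_0^\infty\frac{e^{-c\e tr}}{1+r}\,dr .
$$
This proves \eqref{decay} for $t\ge\e^4$. For $t\le\e^4$ the semigroup is bounded. \qed

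\subsection{Nonlinear stability estimates}

We now prove Theorem \ref{thm:nonlin}. Let $X_s=D(\cA^s)$, so that $X_0=H$ and $X_{1/2}=V$. Interpolation gives $X_s\subset H^{1+2s}$ for $0\le s\le\frac12$, uniformly in $L$. By \eqref{Bbound} and a dyadic spectral decomposition of $\cA$,
$$
\|B\phi\|_H+\|\omega\|+\|\omega\|_L\lesssim\|\phi\|_{X_{7/8}} .
$$

Equation \eqref{NS} reads $\phi_t+\cL\phi=Q(\phi,\phi)$, where
$$
(Q(\phi,\varphi),\zeta)_H=-(\phi_y\Delta\varphi,\zeta_x)+(\phi_x\Delta\varphi,\zeta_y)+(\phi_y\Delta\varphi,\zeta)_L .
$$
For $\phi\in H^{7/4}$ we have $\nabla\phi\in L^8(\Omega)$, with a trace in $L^2(x=L)$. For $\zeta\in H^{5/4}$ we have $\zeta\in L^\infty$ and $\nabla\zeta\in L^{8/3}$. Thus
\begin{equation}\label{bilinear}
\|Q(\phi,\varphi)\|_{X_{-1/8}}\lesssim\|\phi\|_{X_{3/8}}\|\varphi\|_{X_{7/8}} .
\end{equation}

Define $\|\phi\|_\cX=\|e^{\gamma t}\phi\|_{L^\infty_tX_{3/8}}+\|e^{\gamma t}\phi\|_{L^2_tX_{7/8}}$. Write the solution of $\phi_t+\cL\phi=f$, $\phi(0)=\phi_0$, as $\phi_1+\phi_2$, where
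$$
(\partial_t+1+\e\cA)\phi_1=f,\quad\phi_1(0)=\phi_0,\qquad(\partial_t+\cL)\phi_2=(1-B)\phi_1,\quad\phi_2(0)=0 .
$$
Testing the first equation with $e^{2\gamma t}\cA^{3/4}\phi_1$ gives
$$
\|\phi_1\|_\cX\lesssim\e^{-1/2}\|\phi_0\|_V+\e^{-1}\|e^{\gamma t}f\|_{L^2_tX_{-1/8}} .
$$
Estimate \eqref{res} and Plancherel's theorem on $\Re\lambda=-\gamma$ bound $e^{\gamma t}\phi_2$ in $H^1_tH\cap L^2_tX_1$ by $C\e^{-2}\|\phi_1\|_\cX$. Therefore
\begin{equation}\label{duhamel}
\|\phi\|_\cX\lesssim\e^{-5/2}\|\phi_0\|_V+\e^{-3}\|e^{\gamma t}f\|_{L^2_tX_{-1/8}} .
\end{equation}

By \eqref{bilinear} and \eqref{duhamel}, the solution map is a contraction on the ball of radius $C\e^{-5/2}\|\phi_0\|_V$ in $\cX$, provided $c_0$ is small. This gives existence and the decay estimate. Any other solution in the stated class has small $L^2_tX_{7/8}$ norm on short time intervals. The same two estimates, applied to the difference on successive intervals, give uniqueness. \qed

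\section{Amplification above the critical length}\label{sec:amp}

In this section $\delta=\e^{2/7}$. Unstable modes with real wavenumber are known from \cite{GGN,LWZ}. To localize them inside the channel we need a holomorphic family with complex wavenumbers, which we construct directly.

\subsection{Construction of the Tollmien--Schlichting waves}

\begin{proposition}\label{prop:TS}
There are $K,c>0$ and $r_0\in(0,\frac12)$ with the following property for small $\e$. On the disc $|P-iK|\le r_0$ there are holomorphic functions $\Lambda(P)$ and $\varphi(\cdot\,;P)\in H^2_0(0,1)$ such that
$$
\exp\big(\e^{3/7}\Lambda(P)t+\e^{1/7}Px\big)\,\varphi(y;P)
$$
solves \eqref{LNS}, and
$$
\Re\Lambda\ge c,\qquad|\Lambda|\lesssim1,\qquad\|\varphi-U\|_{L^\infty}\lesssim\delta,\qquad\|\varphi\|_{H^2}\lesssim\e^{-1}.
$$
\end{proposition}

\begin{proof}
Write $\Lambda=P\mu+\delta^3P^2$. For $\varphi$ even about $y=\frac12$, we have to solve
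\begin{equation}\label{OS}
(U+\delta\mu)\omega+2\varphi=\frac{\delta^3}P\omega'',\qquad\omega=\varphi''+\delta P^2\varphi\qquad\text{on }(0,\tfrac12),
\end{equation}
with $\varphi'(\frac12)=\omega'(\frac12)=0$ and $\varphi(0)=\varphi'(0)=0$.

\emph{Step 1: the limiting dispersion relation.} With $J$ and $J_1$ as in Appendix \ref{sec:airy}, let
$$
z=P^{1/3}\mu,\qquad a(Y)=\frac{P^{1/3}\Ai(z+P^{1/3}Y)}{J(z)} .
$$
Then $a''=P(Y+\mu)a$ and $\int_0^\infty a=1$. Since $-\Ai'=zJ+J_1$,
$$
\Delta_0(P,\mu):=-\frac{a'(0)}P-\frac{P^2}{60}=\mu+P^{-1/3}\frac{J_1(z)}{J(z)}-\frac{P^2}{60}.
$$
Take $P=iK$ with $K$ large, and let $P\mu$ range over the disc of radius $K^{-1/2}$ about
$$
\Lambda_K=-iK^3/60+\sqrt{60/K}\,e^{-i\pi/4}.
$$
On this disc $|z|\to\infty$ and $\arg z\to-\frac{5\pi}6$ as $K\to\infty$. So \eqref{asym} gives $P\Delta_0=P\mu-\Lambda_K+o(K^{-1/2})$. By Rouch\'e's theorem, $\Delta_0(iK,\cdot)$ has a simple zero $\mu_0$ with $iK\mu_0$ in this disc. Since $\Re\Lambda_K=\sqrt{30/K}$, we have $\Re(iK\mu_0)>0$. Fix $K$, and restrict $(P,\mu)$ to a small closed polydisc about $(iK,\mu_0)$.

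\emph{Step 2: two auxiliary operators.} Let $T=U+\delta\mu-\delta^3P^{-1}\partial_y^2$ on $(0,\frac12)$, with Neumann conditions. For a small fixed $\theta_0>0$, the three numbers $e^{-i\theta_0}$, $e^{-i\theta_0}P$ and $e^{-i\theta_0}P\mu$ have positive real parts. Testing $Tv=f$ with $v$ therefore gives $\delta\|v\|+\delta^2\|v'\|\lesssim\|f\|$. Testing next with $(U+\delta)v$ gives
\begin{equation}\label{Tinv}
\|(U+\delta)T^{-1}f\|\lesssim\|f\| .
\end{equation}

Let $\cV f(y)=\int_y^{1/2}(y'-y)f(y')\,dy'$, so that $\|\cV f\|_{L^\infty}\lesssim\|Uf\|_{L^1}$. The operator $\cV U^{-1}$ is a Volterra operator with bounded kernel. Hence it is compact on $L^2$, and $1+2\cV U^{-1}$ is invertible.

By \eqref{Tinv}, the operators $(T^*)^{-1}U$ are uniformly bounded. For $v\in C_c^\infty((0,\frac12))$ we have $(T^*)^{-1}Uv-v=(T^*)^{-1}(Uv-T^*v)=O(\delta)$. Thus $(T^*)^{-1}U\to1$ strongly, uniformly in $(P,\mu)$. By compactness, $\cV T^{-1}=(\cV U^{-1})(UT^{-1})\to\cV U^{-1}$ in norm. So $1+2\cV T^{-1}$ has a uniformly bounded inverse for small $\e$.

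\emph{Step 3: solution of the equation.} Let $\chi$ be a cut-off equal to $1$ near $y=0$ and to $0$ near $y=\frac12$, and put $\alpha=\delta^{-1}\chi(y)a(y/\delta)$. The function $\alpha_1=(U+\delta\mu)\alpha-\delta^3P^{-1}\alpha''$ equals $-y^2\alpha$ up to exponentially small terms, so $\|\alpha_1\|\lesssim\delta^{3/2}$. For $g\in\mathbb C$, we look for
$$
\varphi=U+\delta\mu+\delta v,\qquad\omega=-2+g\alpha-T^{-1}(2\delta v+g\alpha_1).
$$
The first equation in \eqref{OS} and the condition $\omega'(\frac12)=0$ then hold automatically. The second equation, together with $v(\frac12)=v'(\frac12)=0$, is equivalent to
$$
(1+2\cV T^{-1}+\delta P^2\cV)v=g\delta^{-1}\cV(\alpha-T^{-1}\alpha_1)-P^2\cV(U+\delta\mu).
$$
By Step 2 this has a unique solution, affine in $g$ and holomorphic in $(P,\mu)$, with $\|v\|_{L^\infty}\lesssim1+|g|$.

Since $\|T^{-1}f\|_{L^1}\lesssim\delta^{-1/2}\|f\|$, we get
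$$
\varphi'(0)=1-\int_0^{1/2}(\omega+2-\delta P^2\varphi)\,dy=1-g+O\big(\delta^{1/2}(1+|g|)\big).
$$
So $\varphi'(0)=0$ for a holomorphic choice $g=1+O(\delta^{1/2})$.

\emph{Step 4: the condition $\varphi(0)=0$.} The left side of the first equation in \eqref{OS} equals
$$
\big((U+\delta\mu)\varphi'-U'\varphi\big)'+\delta P^2(U+\delta\mu)\varphi .
$$
We integrate over $(0,\frac12)$ and use $\omega'(0)=g\delta^{-2}a'(0)$. This gives
$$
\frac{\varphi(0)}\delta=-\frac{ga'(0)}P-P^2\int_0^{1/2}(U+\delta\mu)\varphi\,dy=\Delta_0(P,\mu)+O(\delta^{1/2}).
$$
By Rouch\'e's theorem, for $P$ in a fixed disc about $iK$ this function has exactly one zero $\mu(P)$ near $\mu_0$. The zero is holomorphic in $P$. The stated bounds follow from the construction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:amp}}

We form a Gaussian wave packet, a standard device in the study of pseudospectra \cite{TE}. Let $\ell=\e^{1/7}L$, $X=\e^{1/7}(x-L/2)$, $\tau=\e^{3/7}t$ and $r=r_0/2$. Define
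$$
\Phi(t,x,y)=\int_{K-r}^{K+r}\exp\big(-\ell(\xi-K)^2+i\xi X+\Lambda(i\xi)\tau\big)\,\varphi(y;i\xi)\,d\xi .
$$
This solves \eqref{LNS} in $\R\times(0,1)$ with no-slip walls.

For $|X|\ge\ell/4$, replace the segment by the other three sides of the rectangle of height $r/2$ that lies on the side $X\Im\xi>0$. On the vertical sides the Gaussian is at most $e^{-3\ell r^2/4}$. On the horizontal side, $|e^{-\ell(\xi-K)^2+i\xi X}|\le e^{-r|X|/4}$, since $r\le\frac14$. Hence there is $c_3\in(0,1)$ such that, for $\tau\le c_3\ell$ and $|X|\ge\ell/4$,
\begin{equation}\label{tail}
\|\partial_t^i\partial_x^j\Phi(t,x,\cdot)\|_{H^2(0,1)}\lesssim\e^{-1}|X|^{-1},\qquad i\le1,\ j\le3 .
\end{equation}

Let $\chi(x)$ be a smooth cut-off on the scale $L$, equal to $1$ for $|x-L/2|\le L/4$ and supported in $|x-L/2|\le L/3$. Its support lies in the no-slip part of the channel, so $\chi\Phi\in D(\cA)$. Let $t_1=c_3\e^{-2/7}L$, which corresponds to $\tau=c_3\ell$. By \eqref{tail}, the function $F=(\partial_t+\cL)(\chi\Phi)$ satisfies $\|F\|_H\lesssim\e^{-2}$ on $[0,t_1]$. Also $\|\chi\Phi(0)\|_H\lesssim\e^{-2}$.

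On the other hand, Plancherel's theorem and $\Re\Lambda\ge c$ give $\|\Phi(t_1)\|_{L^2(\R\times(0,1))}\gtrsim\ell^{-1/4}e^{cc_3\ell}$. By \eqref{tail}, the part of this norm outside $\{\chi=1\}$ is $O(\e^{-2})$. Duhamel's formula therefore yields
$$
\ell^{-1/4}e^{cc_3\ell}\lesssim\e^{-2}(1+t_1)\sup_{t\le t_1}\|e^{-t\cL}\|_{H\to H}.
$$
If $\ell\ge C_2|\log\e|$ with $C_2$ large, the algebraic factors are absorbed by the exponential. \qed

\section{Construction of the wall layer}\label{sec:layer}

It remains to prove Proposition \ref{prop:layer}. Let $g_i$ be the wall vorticities from Lemma \ref{lem:g}, and put
$$
G_i=e^{-x/L}g_i,\qquad\cG_i=\|h(D)^{1/2}G_i\|,\qquad\cG=\cG_0+\cG_1 .
$$
We work at the wall $y=0$ and write $g=g_0$, $G=G_0$. The other wall is treated by reflection. The definition of $h$ gives
\begin{equation}\label{hfacts}
h(k)\lesssim\jb k^{-1},\qquad\|v\|_{H^{-1/2}}\lesssim h(1)^{-1/2}\|h(D)^{1/2}v\|,\qquad h_*h(1)^{-1/2}\lesssim\kappa^{1/6}.
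\end{equation}
In particular $\cG$ is finite.

\subsection{The symbols}

Let $p=\sigma+ik$ with $L^{-1}\le\sigma\le\e^{-1/4}$. With $J$ as in Appendix \ref{sec:airy}, define for $y\ge0$
$$
z(y)=\frac{\lambda-\e p^2+py}{\e^{1/3}p^{2/3}},\qquad\rho(y)=\Big(\frac p\e\Big)^{1/3}\frac{\Ai(z(y))}{J(z(y))},\qquad M(y)=\exp\Big(-\int_0^y\rho\Big),
$$
and
$$
E(p,y)=\frac{\Ai(z(y))}{\Ai(z(0))}=-\frac{M'(y)}{\rho(0)} .
$$
Then $\e E_{yy}=(\lambda-\e p^2+py)E$ and $E(p,0)=1$. For $\sigma=L^{-1}$ we also set
\begin{equation}\label{S}
\theta(k)=|k|\int_0^\infty e^{-|k|y}M\,dy,\qquad S(k)=\int_0^\infty e^{-|k|y}E\,dy=\frac{1-\theta(k)}{\rho(0)} .
\end{equation}

\begin{lemma}\label{lem:symbol}
For $j\le3$ we have $|\partial_k^jE|\lesssim|p|^{-j}e^{-cy/h(k)}$. Moreover,
\begin{equation}\label{theta}
|\theta|\le1-c,\qquad|\theta'|+|S|\lesssim h,\qquad\Re\big[S\,(1-\bar\theta)\big]\gtrsim h .
\end{equation}
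If $\chi$ is bounded and $\jb k^{1/2}\widehat{\chi'}$ has uniformly bounded $L^1$ norm, then
\begin{equation}\label{comm}
\|[\chi,\theta(D)]G\|\lesssim\kappa^{1/6}\cG_0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta_0$ be as in Lemma \ref{lem:airy}. For $c_1$ and $\e$ small, $\Re(\lambda-\e p^2)\ge\e k^2-\eta_0\e^{1/3}|p|^{2/3}$. So that lemma applies to $z(y)$ for all $y\ge0$. The same inequality shows that
$$
\tilde h^{-1}:=|p/\e|^{1/3}\jb{z(0)}^{1/2}\simeq|p/\e|^{1/3}+(|\lambda|/\e)^{1/2}+|k| .
$$
Thus $\tilde h\lesssim h$, and $\tilde h\simeq h$ when $\sigma=L^{-1}$.

Put $Y=|p/\e|^{1/3}y=|z(y)-z(0)|\le y/\tilde h$. On at least half of the segment from $z(0)$ to $z(y)$ we have $|z|\ge|z(0)|/4$. Lemma \ref{lem:airy} then gives
$$
|M(y)|\le e^{-cy/\tilde h},\qquad\Re\rho(0)\simeq|\rho(0)|\simeq\tilde h^{-1}.
$$
For $j\ge1$ we have $|(p\partial_p)^jz(y)|\lesssim\jb{z(0)}+Y\lesssim(1+Y)\jb{z(y)}$. Hence
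$$
|(p\partial_p)^j\rho(y)|\lesssim\tilde h^{-1}(1+y/\tilde h)^{j+1},\qquad j\ge0 .
$$
It follows that $|\partial_k^jM|+|\partial_k^jE|\lesssim|p|^{-j}e^{-cy/\tilde h}$, and this gives $|\theta'|+|S|\lesssim h$. Since $|k|h\le1$, we also get $|\theta|\le|k|h/(|k|h+c)\le1-c'$. Finally,
$$
\Re\big[S(1-\bar\theta)\big]=|1-\theta|^2\Re\frac1{\rho(0)}\gtrsim h .
$$

For $k''$ between $k$ and $k'$ we have $h(k')^{-1}\lesssim h(k'')^{-1}+\e^{-1/3}\jb{k-k'}$. Multiplying by $h(k'')^2$, which is at most $\delta^2$, gives $h(k'')^2\lesssim\kappa^{1/3}\jb{k-k'}h(k')$. Therefore
$$
|\theta(k)-\theta(k')|\lesssim\kappa^{1/6}|k-k'|\jb{k-k'}^{1/2}h(k')^{1/2}.
$$
Young's inequality for convolutions yields \eqref{comm}.
\end{proof}

\subsection{The layer and its error}

Define $\omega^a$ on $\R\times(0,\infty)$ by
$$
e^{-\sigma x}\omega^a=E(\sigma+iD,y)(e^{-\sigma x}g).
$$
Since $g$ has compact support, Cauchy's theorem shows that $\omega^a$ does not depend on $\sigma\in[L^{-1},\e^{-1/4}]$. It solves $(\lambda+y\partial_x-\e\Delta)\omega^a=0$ and has boundary value $g$.

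Take $\sigma=L^{-1}$. By Plancherel's theorem and $|p|h^3\le\e$,
\begin{equation}\label{wa}
\|e^{-x/L}y^j\omega^a\|\lesssim h_*^j\cG_0\quad(j=0,1,2),\qquad\|e^{-x/L}y^3\omega^a_x\|\lesssim\e\cG_0 .
\end{equation}
Likewise, the $L^2$ norm of $\omega^a$ on $(0,L)\times(\frac13,\infty)$ is $O(e^{-c/\delta}\cG_0)$.

Now take $\sigma=\e^{-1/4}$. Since $g$ vanishes for $x<d$, the $L^2$ norm of $\omega^a$ on $(0,\frac d2)\times(0,\infty)$ is $O(e^{-c\e^{-1/4}}\|G\|_{H^{-1/2}})$. By \eqref{hfacts} and $|\lambda|\le\e^{-4}$, both of these norms are $O(\e\cG_0)$.

Next we claim that
\begin{equation}\label{outtrace}
\|\omega^a\|_L+\|\omega^a_x\|_L\lesssim\cG_0 .
\end{equation}
Take $\sigma=L^{-1}$ and split the symbols $p^iE$, $i=0,1$, smoothly into parts supported in $|k|\le2$ and $|k|\ge1$. The first part contributes at most $C\int_{|k|\le2}h^{1/2}|\hat G|\,dk\lesssim\cG_0$. By Lemma \ref{lem:symbol} with $j=3$, the kernel $\mathcal K$ of the second part satisfies $\|x^3\mathcal K\|_{H^1_xL^2_y}\lesssim h(1)^{1/2}$. The support of $G$ is at distance at least $d$ from $x=L$. So this part contributes $O(h(1)^{1/2}\|G\|_{H^{-1/2}})=O(\cG_0)$, which proves \eqref{outtrace}.

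Let $\chi_2(x,y)$ be a product cut-off that equals $1$ for $x\ge\frac d2$, $y\le\frac13$, and vanishes if $x\le\frac d4$ or $y\ge\frac12$. Set $\omega_0^b=\chi_2\omega^a$. Let $\omega^b_1$ be the corresponding layer at $y=1$, and let $\omega^b=\omega_0^b+\omega_1^b$. Part (i) of Proposition \ref{prop:layer} follows from \eqref{wa} and \eqref{outtrace}.

For $\zeta\in\cW$, Green's formula and $U-y=-y^2$ give
\begin{equation}\label{layereq}
\lambda(\omega_0^b,\zeta)-(U\omega^b_0,\zeta_x)+(U\omega_0^b,\zeta)_L-\e(\omega_0^b,\Delta\zeta)-\e\langle g,\partial_n\zeta(\cdot,0)\rangle=\langle f^b,\zeta\rangle,
\end{equation}
where
$$
\langle f^b,\zeta\rangle=-(\chi_2y^2\omega^a_x,\zeta)+\e(\chi_2\omega^a_x,\zeta)_L+(U\chi_{2x}\omega^a,\zeta)+\e(\omega^a,2\nabla\chi_2\cdot\nabla\zeta+\zeta\Delta\chi_2).
$$
The bounds above and $\|\zeta/y\|\lesssim\|\zeta_y\|$ show that $\|f^b\|_*\lesssim\e\cG_0$.

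By \eqref{wallvort}, the equation $(\lambda+\cL)\phi=F$ says that
$$
\lambda(\omega,\zeta)-(U\omega+2\phi,\zeta_x)+(U\omega+2\phi,\zeta)_L-\e(\omega,\Delta\zeta)-\e\sum_i\langle g_i,\partial_n\zeta(\cdot,i)\rangle=-(F,\zeta)_H .
$$
We subtract \eqref{layereq} and its analogue at $y=1$. The wall terms cancel. So, for $w=\omega-\omega^b$, the functional $\zeta\mapsto(w,\Delta\zeta)$ is bounded in the norm of $H$. Since $\Delta\cW=L^2$, this means that $w\in H$, and the resulting identity is \eqref{outer}. This proves part (ii).

\subsection{Coercivity of the slip relation}

We first compute the slip velocity of the layer. Let $\eta\in H^{-1/2}(\R)$ be supported in $\overline\Gamma$. We claim that
\begin{equation}\label{slipb}
-\langle\partial_n\phi^b(\cdot,0),e^{-x/L}\eta\rangle=(S(D)G,\eta)+O\big(\kappa^{1/6}\cG\,\|h(D)^{1/2}\eta\|\big).
\end{equation}
Let $\chi_1$ be a cut-off supported in $(\frac d2,L-\frac d2)\times[0,\frac13)$ and equal to $1$ in a fixed neighborhood of $\overline\Gamma\times\{0\}$. Put $\eta^\sharp=e^{-y|D|}\eta$ and $\Theta=\chi_1e^{-x/L}\eta^\sharp$. By Green's formula, the left side of \eqref{slipb} equals $(\omega^b,\Theta)-(\phi^b,\Delta\Theta)$.

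Since $\eta^\sharp$ is harmonic, one integration by parts gives
$$
|(\phi^b,\Delta\Theta)|\lesssim\|\nabla\phi^b\|\|\eta^\sharp\|_{L^2(\Omega)}\lesssim h_*\cG\|\eta\|_{H^{-1/2}} .
$$
Here we used $\|\nabla\phi^b\|=\|\omega^b\|_*\lesssim\|U\omega^b\|$. By \eqref{S},
$$
(\omega^b,\Theta)=(S(D)G,\eta)-\big(e^{-x/L}\omega^a,(1-\chi_1)\eta^\sharp\big)_{L^2(\R\times(0,\infty))}.
$$
The operator $y^{-1}e^{-y|D|}$ has kernel $\pi^{-1}(x^2+y^2)^{-1}$. After a smooth truncation near the origin, its $W^{1,1}_x$ norm is $O((1+y)^{-1})$. Hence $\|y^{-1}(1-\chi_1)\eta^\sharp\|\lesssim\|\eta\|_{H^{-1/2}}$. By \eqref{wa}, the last inner product is also $O(h_*\cG\|\eta\|_{H^{-1/2}})$. Now \eqref{slipb} follows from \eqref{hfacts}.

We turn to the choice of $\eta$. Since $m_0(d)>0$, there is $\chi\in C_c^\infty(\Gamma)$ with $0\le\chi\le1$ such that $m\gtrsim1$ on $\overline\Gamma\cap\operatorname{supp}(1-\chi)$. We take its two transitions to have fixed profiles. Then \eqref{comm} applies to both $\chi$ and $m$. Write $\theta=\theta(D)$ and set
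$$
\eta=G-\chi\theta G=(1-\theta)G+(1-\chi)\theta G,\qquad n=\|mG\| .
$$
The number $n$ is finite by Lemma \ref{lem:g}. Since $\|(1-\chi)G\|\lesssim n$, estimate \eqref{comm} gives $\|(1-\chi)\theta G\|\lesssim n+\kappa^{1/6}\cG_0$. Consequently $\|h(D)^{1/2}\eta\|\lesssim\cG_0+n$. By \eqref{theta} and $\|S(D)G\|\lesssim\delta^{1/2}\cG_0$,
\begin{equation}\label{coer1}
\Re(S(D)G,\eta)\ge c\cG_0^2-C\kappa^{1/6}\cG_0(\cG_0+n).
\end{equation}

Next, $m\eta=mG-\chi\theta(mG)-\chi[m,\theta]G$ belongs to $L^2$. On $\Gamma$ we have $\partial_n\phi=mj_\phi$ and $e^{-x/L}j_\phi=mG$. Mollifying $\eta$ and using Friedrichs' commutator lemma, we obtain $\langle\partial_n\phi(\cdot,0),e^{-x/L}\eta\rangle=(mG,m\eta)$. Since $|\theta|\le1-c$,
\begin{equation}\label{coer2}
\Re\langle\partial_n\phi(\cdot,0),e^{-x/L}\eta\rangle\ge cn^2-C\kappa^{1/6}n\cG_0 .
\end{equation}

Finally $\psi=\phi-\phi^b$. Adding \eqref{slipb}, \eqref{coer1} and \eqref{coer2} gives
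$$
\cG_0^2+n^2\lesssim|\langle s_0,\eta\rangle|+\kappa^{1/6}\cG(\cG_0+n)\lesssim\big(\|h(D)^{-1/2}s_0\|+\kappa^{1/6}\cG\big)(\cG_0+n).
$$
Thus $\cG_0\lesssim\|h(D)^{-1/2}s_0\|+\kappa^{1/6}\cG$. We add the same estimate for the upper wall and take $\kappa$ small. This proves part (iii), and completes the proof of Proposition \ref{prop:layer}. \qed

\appendix
\section{The Airy function}\label{sec:airy}

Let $J(z)=\int_z^{+\infty}\Ai$, $J_1(z)=\int_z^{+\infty}J$ and $r=\Ai/J$. The classical expansion of $\Ai$ \cite{Ol} and integration by parts give, as $z\to\infty$ in any sector $|\arg z|\le\pi-c$,
\begin{equation}\label{asym}
r(z)=z^{1/2}\big(1+O(|z|^{-3/2})\big),\qquad\frac{J_1(z)}{J(z)}=z^{-1/2}\big(1+O(|z|^{-3/2})\big).
\end{equation}

We also use the following result of \cite[Section 8 of the arXiv version]{CLWZ}, which rests on work of Wasow \cite{Wa} and Romanov \cite{Ro}. The function $A_0(\zeta)=J(e^{i\pi/6}\zeta)$ has no zeros in $\Im\zeta\le0$, and in this half-plane
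\begin{equation}\label{CLWZ}
|A_0'/A_0|\lesssim\jb\zeta^{1/2},\qquad\Re(A_0'/A_0)\le-c\jb\zeta^{1/2}.
\end{equation}
This covers imaginary $p$ in the next lemma. We need the whole right half-plane.

\begin{lemma}\label{lem:airy}
There is $\eta_0>0$ such that, if $\Re p>0$, $\Re\mu\ge-\eta_0|p|^{2/3}$ and $z=\mu p^{-2/3}$, then $J(z)\ne0$ and
$$
\Re\big(p^{1/3}r(z)\big)\gtrsim|p|^{1/3}\jb z^{1/2},\qquad|r^{(j)}(z)|\lesssim_j\jb z^{1/2-j}\quad(j\ge0).
$$
\end{lemma}

\begin{proof}
By \eqref{CLWZ} and complex conjugation, $J\ne0$ and $|r|\simeq\jb z^{1/2}$ on the sector $|\arg z|\le\frac{5\pi}6$. Compactness, \eqref{asym} and Cauchy's estimates give the bounds on $r^{(j)}$ in a uniform neighborhood of this sector.

Suppose that $\Re\mu\ge0$. The function $f(p)=p^{1/3}r(\mu p^{-2/3})$ is holomorphic in $\Re p>0$ and is $O(|p|^{1/3}+|\mu|^{1/2})$. For imaginary $p\ne0$, \eqref{CLWZ} and its conjugate show that $\Re(e^{\pm ic}f)\ge0$ for a fixed $c>0$. By the Phragm\'en--Lindel\"of principle these two inequalities hold for $\Re p>0$. Hence $\Re f\gtrsim|f|\gtrsim|p|^{1/3}\jb z^{1/2}$.

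If $-\eta_0|p|^{2/3}\le\Re\mu<0$, replace $\mu$ by $i\Im\mu$. This moves $z$ by at most $\eta_0$, and so changes $r(z)$ by $O(\eta_0)$. The lower bound persists for $\eta_0$ small.
\end{proof}

\begin{thebibliography}{CLWZ}

\bibitem[AH]{AH} Y. Almog and B. Helffer, \emph{On the stability of symmetric flows in a two-dimensional channel}, arXiv:2212.12827.

\bibitem[BH]{BH} J. C. Buell and P. Huerre, \emph{Inflow/outflow boundary conditions and global dynamics of spatial mixing layers}, Center for Turbulence Research, Proceedings of the Summer Program, 1988.

\bibitem[CLSZ]{CLSZ} Q. Chen, H. Li, S. Shen and Z. Zhang, \emph{Asymptotic stability of the symmetric flow via inviscid damping and enhanced dissipation}, arXiv:2510.18361.

\bibitem[CLWZ]{CLWZ} Q. Chen, T. Li, D. Wei and Z. Zhang, \emph{Transition threshold for the 2-D Couette flow in a finite channel}, Arch. Ration. Mech. Anal. 238 (2020), 125--183; arXiv:1808.08736.

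\bibitem[De]{De} R. J. Deissler, \emph{The convective nature of instability in plane Poiseuille flow}, Phys. Fluids 30 (1987), 2303--2305.

\bibitem[GGN]{GGN} E. Grenier, Y. Guo and T. T. Nguyen, \emph{Spectral instability of general symmetric shear flows in a two-dimensional channel}, Adv. Math. 292 (2016), 52--110.

\bibitem[GW]{GW} Y. Guo and Y. Wang, \emph{Stability of inflow problem for hyperbolic systems}, arXiv:2604.17334.

\bibitem[GY]{GY} Y. Guo and Z. Yang, \emph{Asymptotic stability of symmetric flows with viscous inflow boundary condition}, arXiv:2602.17059.

\bibitem[LWZ]{LWZ} H. Li, Y. Wang and Z. Zhang, \emph{Neutral curves and traveling waves in plane Poiseuille flow}, arXiv:2607.21265.

\bibitem[Lin]{Lin} C. C. Lin, \emph{The Theory of Hydrodynamic Stability}, Cambridge University Press, 1955.

\bibitem[Ol]{Ol} F. W. J. Olver, \emph{Asymptotics and Special Functions}, Academic Press, 1974.

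\bibitem[Ro]{Ro} V. A. Romanov, \emph{Stability of plane-parallel Couette flow}, Funct. Anal. Appl. 7 (1973), 137--146.

\bibitem[Sm]{Sm} F. T. Smith, \emph{Upstream interactions in channel flows}, J. Fluid Mech. 79 (1977), 631--655.

\bibitem[TE]{TE} L. N. Trefethen and M. Embree, \emph{Spectra and Pseudospectra}, Princeton University Press, 2005.

\bibitem[Wa]{Wa} W. Wasow, \emph{On small disturbances of plane Couette flow}, J. Res. Nat. Bur. Standards 51 (1953), 195--202.

\bibitem[XR]{XR} L. Xu and Z. Rusak, \emph{The stability of plane Poiseuille flow in a finite-length channel}, J. Fluids Eng. (2022), doi:10.1115/1.4052643.

\end{thebibliography}

\end{document}
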